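\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\fBCS}{\mathsf{f}_{\mathrm{BCS}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sG}{\mathsf{G}}
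\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}

\title{Anderson's theorem, Abrikosov--Gor'kov theory,\\ and the universality of the BCS energy gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the BCS functional on $\Z^d$, $d\ge2$, with an attractive interaction of finite range and a Gaussian random potential, which may depend on the spin. The functional is minimized over all states, separately for each realization of the disorder. We prove that, at weak coupling and down to zero temperature, its minimum is given by the Abrikosov--Gor'kov theory of superconducting alloys, with an exponentially small error. The scattering rate may be exponentially large compared to the critical temperature. If the leading pairing channel is non-degenerate, we also determine the order parameter and the density of states of every minimizer. This proves Anderson's theorem, the Abrikosov--Gor'kov formula for the critical temperature, and the existence of gapless superconductivity in this model. We conclude that the universal BCS curve for the ratio $\Xi(T)/T_c$ fails for clean anisotropic superconductors, and that non-magnetic disorder restores it whenever the gap function has non-zero average over the Fermi surface.
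\end{abstract}

\section{Introduction}\label{sec:intro}

According to the theory of Bardeen, Cooper and Schrieffer (BCS) \cite{BCS57}, the energy gap $\Xi$ of a weakly coupled superconductor with critical temperature $T_c$ obeys the law
\begin{equation}\label{eq:univ}
\Xi(T)\approx T_c\,\fBCS(h),\qquad h=\sqrt{1-T/T_c}.
\end{equation}
The function $\fBCS\ge0$ does not depend on the material. It is determined by
\begin{equation}\label{eq:fBCS}
\int_\R\Bigg\{\frac{\tanh\frac{\sqrt{x^2+\fBCS(h)^2}}{2(1-h^2)}}{\sqrt{x^2+\fBCS(h)^2}}-\frac{\tanh\frac x2}{x}\Bigg\}\ud x=0 .
\end{equation}
Langmann and Triola \cite{LT23} and Henheik and Lauritsen \cite{HL23} have established \eqref{eq:univ} for a gas that is invariant under translations and rotations. A metal has neither symmetry. The lattice makes the gap function vary along the Fermi surface, which changes the ratio $\Xi/T_c$ \cite{Pok61}. In addition, impurities scatter the electrons at a rate that is often much larger than $T_c$, so that they cannot be treated as a perturbation.

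The accepted explanation of why \eqref{eq:univ} is nevertheless observed is due to Anderson \cite{And59} and to Abrikosov and Gor'kov (AG) \cite{AG59}. Non-magnetic impurities do not affect the thermodynamics of an isotropic superconductor, a statement known as \emph{Anderson's theorem}. In an anisotropic one they average the gap over the Fermi surface \cite{MK63,Hoh64}. Magnetic impurities, in contrast, lower $T_c$ and can close the gap without destroying superconductivity \cite{AG61}. These arguments assume that the order parameter is the same at every point of the random sample (see the discussion in \cite{BVZ06}). The AG theory further discards all diagrams with crossing impurity lines.

In this paper we derive these predictions from the BCS functional without either assumption. There are three results. Theorem~\ref{thm:energy} identifies the free energy with the minimum of the AG functional. Theorem~\ref{thm:states} determines the order parameter and the density of states of every minimizer. Theorem~\ref{thm:univ} draws the consequences for the law \eqref{eq:univ}.

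The main difficulty is the lower bound on the free energy. The order parameter is free to adapt to the disorder, and to vary on the scale of the coherence length, where no gradient expansion is available. We do not compute the energy of such configurations. We bound it by a \emph{local} expression, using a Hamilton--Jacobi inequality for the self-consistent Born approximation and an inequality for determinants. Both inequalities are asymptotically sharp for homogeneous states.

\subsection{Mathematical formulation of BCS theory}

Let $d\ge2$ and $\Lambda=(\Z/L\Z)^d$, which we identify with $\{0,\dots,L-1\}^d$. We write $\Av_y=|\Lambda|^{-1}\sum_{y\in\Lambda}$, and $\mathrm{d}p$ is the normalized measure on $\mathbb T^d=(\R/2\pi\Z)^d$. The kinetic energy minus the chemical potential is a Fourier multiplier $\xi(p)$, and the electrons attract each other through the potential $-\lambda v$ with $\lambda>0$.

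\begin{assumption}\label{ass:basic}
The function $v:\Z^d\to[0,\infty)$ is even and has finite, non-empty support $\cR$. The function $\xi$ is a real, even trigonometric polynomial. The Fermi surface $S_F=\{\xi=0\}$ is non-empty and $\nabla\xi\ne0$ on it. None of the functions $\xi(\cdot+q)$, $q\in\mathbb T^d\setminus\{0\}$, and $e\cdot\nabla\xi$, $e\in\R^d\setminus\{0\}$, vanishes on a non-empty open subset of $S_F$.
\end{assumption}

The last condition excludes nesting. It holds for $\xi(p)=-2\sum_j\cos p_j-\mu$ at every non-critical value $0\ne\mu\in(-2d,2d)$, see Appendix~\ref{app:example}. The density of states at the Fermi level and the average over $S_F$ are
\[
N=\int\delta(\xi(p))\ud p,\qquad \av g=\frac1N\int g(p)\,\delta(\xi(p))\ud p .
\]

The impurities are described by independent centered Gaussian vectors $(W_\uparrow(x),W_\downarrow(x))$, $x\in\Z^d$, with
\[
\EE W_\uparrow(x)^2=\EE W_\downarrow(x)^2=\sigma^2,\qquad \EE W_\uparrow(x)W_\downarrow(x)=\rho\sigma^2,\qquad 0\le\rho\le1 .
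\]
For $\rho=1$ the disorder is non-magnetic. For $\rho<1$ it contains a random exchange field. The \emph{scattering rate} is
\[
\nu=\pi N\sigma^2 .
\]
A BCS state is an operator
\[
\Gamma=\begin{pmatrix}\gamma_\uparrow&\alpha\\ \alpha^*&1-\overline{\gamma_\downarrow}\end{pmatrix},\qquad 0\le\Gamma\le1,
\]
on $\ell^2(\Lambda)\otimes\CC^2$. Its entropy is $S[\Gamma]=-\Tr[\Gamma\log\Gamma+(1-\Gamma)\log(1-\Gamma)]$, and its free energy per site at temperature $T\ge0$ is
\begin{equation}\label{eq:functional}
\mathcal F_T[\Gamma]=\frac1{|\Lambda|}\Big\{\Tr(\xi+W_\uparrow)\gamma_\uparrow+\Tr(\xi+W_\downarrow)\gamma_\downarrow-TS[\Gamma]-\lambda\sum_{x,y}v(x-y)|\alpha(x,y)|^2\Big\}.
\end{equation}
This is the lattice version of the functional of \cite{HHSS08,FHSS12}, without the restriction to spin-symmetric states. We study the random variable
\[
F_L=\min_\Gamma\mathcal F_T[\Gamma]-\min_{\Gamma:\,\alpha=0}\mathcal F_T[\Gamma].
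\]

\subsubsection{Order parameter and density of states}

The gap function of a state is $\Delta(x,y)=-\lambda v(x-y)\alpha(x,y)$. We regard it as a \emph{pair field} $\phi:\Lambda\to\CC^\cR$ by setting
\begin{equation}\label{eq:field}
\phi_y(r)=\Delta(y+r,y),\qquad \hat\phi_y(p)=\sum_r\phi_y(r)\ee^{-\I p\cdot r}.
\end{equation}
Conversely, every pair field defines an operator $\Delta=\Delta_\phi$. If $E_j$ are the eigenvalues of
\[
H_\phi=\begin{pmatrix}\xi+W_\uparrow&\Delta_\phi\\ \Delta_\phi^*&-\xi-W_\downarrow\end{pmatrix},
\]
then the density of states, relative to that of the normal metal, is the measure
\[
\nn_\phi=\frac1{4N|\Lambda|}\sum_j\big(\delta_{E_j}+\delta_{-E_j}\big).
\]
In a large sample, rare configurations of the potential may produce a few eigenvalues near zero, or small superconducting islands. We therefore define the critical temperature and the energy gap through the weak-coupling limits of the bulk quantities $\Av_y|\phi_y|^2$ and $\nn_\phi$.

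\subsubsection{Weak coupling}

For $T>0$ consider the quadratic form
\[
\sQ_T(\phi)=\sum_{r\in\cR}\frac{|\phi(r)|^2}{\lambda v(r)}-\int\frac{\tanh(\xi/2T)}{2\xi}\,|\hat\phi|^2\ud p,\qquad\phi\in\CC^\cR .
\]
The critical temperature $T_0$ of the clean system is the smallest $T$ with $\sQ_T\ge0$. This is the linear criterion of \cite{HHSS08}. We put $\sQ=\sQ_{T_0}$, which is a non-negative form with non-trivial kernel. For small $T$ the integral equals $N\av{|\hat\phi|^2}\log(1/T)+O(|\phi|^2)$, see \eqref{eq:Pi} below. Hence, as $\lambda\to0$,
\begin{equation}\label{eq:weak}
\lambda N\log\frac1{T_0}\to\frac1{e_*},\qquad
\lambda\sQ(\phi)\to\sum_r\frac{|\phi(r)|^2}{v(r)}-\frac{\av{|\hat\phi|^2}}{e_*},\qquad
e_*:=\max_{\phi\ne0}\frac{\av{|\hat\phi|^2}}{\sum_r|\phi(r)|^2/v(r)}>0 .
\end{equation}
In particular, $T_0$ is exponentially small in $1/\lambda$. For the results on minimizers we assume the following.

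\begin{assumption}\label{ass:simple}
The maximizer $\phi_*$ in \eqref{eq:weak} is unique up to a constant factor.
\end{assumption}

The map $\phi(r)\mapsto\overline{\phi(-r)}$ preserves the quotient in \eqref{eq:weak} and conjugates $\hat\phi$. We may thus normalize $\phi_*$ so that the \emph{form factor} $u=\hat\phi_*|_{S_F}$ is real, $\av{u^2}=1$ and $\av u\ge0$. For an on-site interaction $u\equiv1$. For $d$-wave pairing $\av u=0$. A small finite-range perturbation of an on-site interaction gives $\av u>0$, with $u$ in general not constant.

\subsection{Previous mathematical results}

\subsubsection{BCS theory}

For translation invariant states and radial interactions, the law \eqref{eq:univ} was proved at $T=0$ in \cite{HS08,HLR23} and at positive temperature in \cite{LT23,HL23}. Conditions under which minimizers of the clean functional are translation invariant are given in \cite{DGHL18}. External fields are treated in \cite{FHSS12,DHM23}, where Ginzburg--Landau theory is derived. There the fields are deterministic and slowly varying, and $T$ is close to $T_c$. We are not aware of an earlier derivation of Anderson's theorem or of the AG theory from the BCS functional.

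\subsubsection{Weak disorder}

For non-interacting electrons, the kinetic and diffusive regimes were reached in \cite{EY00,ESY07} by diagrammatic expansions. Black, Drogin and Hern\'andez \cite{BDH25a,BDH25b} found a simpler route, based on the non-commutative Khintchine inequality, $\ell^4$-bounds on the resolvent, and a self-consistent equation. Our treatment of the resolvent at a \emph{fixed} pair field follows their strategy. We give the proofs, since we need matrix-valued spectral parameters that are not translation invariant.

\subsection{Outline of the paper}

Section~\ref{sec:results} introduces the AG functional and states the three theorems. They are proved in Section~\ref{sec:proofs}, where the main estimate is Proposition~\ref{prop:main}. Appendix~\ref{app} contains the proofs of some elementary lemmas.

\section{Main Results}\label{sec:results}

We begin with the limiting theory, in which the universal function can be seen to emerge.

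\subsection{The Abrikosov--Gor'kov approximation}

Let $\mm_T=2\pi T\sum_{j\ge0}\delta_{(2j+1)\pi T}$ for $T>0$, and let $\mm_0$ be Lebesgue measure on $(0,\infty)$. For $\omega>0$ and $g\in C(S_F)$ define
\begin{equation}\label{eq:ell}
\ell_\omega(g)=\sup_{|n|\le1}\big\{\re\av{\bar gn}-J(n)\big\},\qquad
J(n)=\omega\big(1-\av{n_0}\big)+\frac\nu2\big(1-\av{n_0}^2-\rho|\av n|^2\big).
\end{equation}
Here $n\in C(S_F)$ is complex-valued and $n_0=\sqrt{1-|n|^2}$. Further, let
\[
\cP^\Omega(g)=\av{|g|^2}\int_0^\Omega\frac{\mathrm d\mm_{T_0}(\omega)}\omega-2\int_0^\Omega\ell_\omega(g)\ud\mm_T(\omega),\qquad \cP(g)=\lim_{\Omega\to\infty}\cP^\Omega(g).
\]
The \emph{AG functional} is the following function of finitely many variables:
\begin{equation}\label{eq:AG}
\cE_{\rm AG}(\phi)=\sQ(\phi)+N\,\cP(\hat\phi),\qquad\phi\in\CC^\cR .
\end{equation}
This form of the free energy goes back to Eilenberger \cite{Eil68}, see also \cite[Eqs.~(42)--(43)]{Kog09}. The next two lemmas are proved in Appendix~\ref{app:AG}. The first implies that the limit $\cP$ exists.

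\begin{lem}[Properties of $\ell_\omega$]\label{lem:ell}
\begin{itemize}
\item[(i)] With $E=\sqrt{(\omega+\nu s)^2+|g+\rho\nu z|^2}$, we have
\begin{equation}\label{eq:dual}
\ell_\omega(g)=\max_{s\ge0,\,z\in\CC}\Big\{\av E-\omega-\frac\nu2\big(1+s^2+\rho|z|^2\big)\Big\}.
\end{equation}
The maximum is attained at the unique solution with $s\ge0$ of the \emph{AG equations}
\begin{equation}\label{eq:AGeq}
s=\Big\langle\frac{\omega+\nu s}E\Big\rangle,\qquad z=\Big\langle\frac{g+\rho\nu z}E\Big\rangle .
\end{equation}
The function $\omega\mapsto\ell_\omega(g)$ is convex, and $s-1$ is a subgradient.
\item[(ii)] We have $0\le\ell_\omega(g)\le\av{|g|}$ and $|\ell_\omega(g)-\ell_\omega(g')|\le\|g-g'\|_\infty$. With a numerical constant $C$,
\[
0\le q_\omega(g)-\ell_\omega(g)\le C\frac{\|g\|_\infty^4}{\omega^3},\qquad
2q_\omega(g):=\frac{\av{|g|^2}-|\av g|^2}{\omega+\nu}+\frac{|\av g|^2}{\omega+(1-\rho)\nu}.
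\]
\end{itemize}
\end{lem}

\begin{lem}[The critical temperature]\label{lem:Tc}
Let $u\in C(S_F)$ be real with $\av{u^2}=1$, and let $0\le T\le T_0$. Then $\cP(\psi u)$ is a strictly convex function of $\psi^2$ and has a unique minimizer $\psi\ge0$. We have $\psi>0$ if and only if $T<T_c$, where $T_c$ is the unique solution of
\begin{equation}\label{eq:Tc}
\log\frac{T_0}{T_c}=\big(1-\av u^2\big)\,U\Big(\frac\nu{2\pi T_c}\Big)+\av u^2\,U\Big(\frac{(1-\rho)\nu}{2\pi T_c}\Big),\quad
U(x)=\sum_{j\ge0}\Big(\frac1{j+\frac12}-\frac1{j+\frac12+x}\Big),
\end{equation}
and $T_c=0$ if there is no solution.
\end{lem}

For $u\equiv1$, \eqref{eq:Tc} is the formula of \cite{AG61}. The general case was found by Openov \cite{Ope97}.

\subsection{Free energy and minimizers of the BCS functional}

Our first theorem allows any degeneracy of the pairing channel.

\begin{thm}[Derivation of the AG theory]\label{thm:energy}
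Under Assumption~\ref{ass:basic} there are $\kappa,\lambda_0>0$, depending only on $\xi$ and $v$, such that the following holds. Let
\[
0<\lambda<\lambda_0,\qquad 0\le T\le T_0,\qquad 0\le\nu\le T_0^{1-\kappa},\qquad 0\le\rho\le1 .
\]
Then almost surely, for all sufficiently large $L$,
\[
\Big|F_L-\min_{\phi\in\CC^\cR}\cE_{\rm AG}(\phi)\Big|\le T_0^{2+\kappa}.
\]
\end{thm}

The natural scale of both terms is $T_0^2$. On this scale the error is $O(\ee^{-c/\lambda})$, while $\nu/T_0$ may be as large as $\ee^{c/\lambda}$.

Next we fix $T/T_0$, $\nu/T_0$ and $\rho$. By homogeneity, the ratios $\psi/T_0$ and $T_c/T_0$ from Lemma~\ref{lem:Tc} are then independent of $\lambda$.

\begin{thm}[Order parameter and density of states]\label{thm:states}
Let Assumptions~\ref{ass:basic} and \ref{ass:simple} hold, and fix $T/T_0\in[0,1]$, $\nu/T_0\ge0$ and $\rho\in[0,1]$. Let $s(\omega)$ be given by \eqref{eq:AGeq} with $g=\psi u$. There is a unique even measure $\nn$ on $\R$ with
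\[
s(\omega)=\frac1\pi\int\frac{\omega}{E^2+\omega^2}\ud\nn(E),\qquad\omega>0 .
\]
Let $\chi\in C_c(\R)$ and $\varsigma>0$, and let $\lambda$ be sufficiently small. Then almost surely, for all sufficiently large $L$, we have $|F_L-N\cP(\psi u)|\le\varsigma T_0^2$, and the pair field $\phi$ of every minimizer of \eqref{eq:functional} satisfies
\begin{align}
\Av_y\,\min_{\vartheta\in\R}\big|\phi_y-\ee^{\I\vartheta}\psi\,\phi_*\big|^2&\le\varsigma\,T_0^2,\label{eq:orderpar}\\
\Big|\int\chi(E/T_0)\ud(\nn_\phi-\nn)(E)\Big|&\le\varsigma\,T_0.\label{eq:dos}
\end{align}
If $\cR=\{0\}$ and $\rho=1$, these statements hold uniformly in $0\le\nu\le T_0^{1-\kappa}$.
\end{thm}

Thus the modulus of the order parameter is asymptotically constant and non-random, and the bulk critical temperature is the number $T_c$ in \eqref{eq:Tc}. In view of \eqref{eq:dos}, the \emph{energy gap} is
\[
\boxed{\ \Xi(T):=\min\{|E|:E\in\operatorname{supp}\nn\}.\ }
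\]

\subsection{Universal behavior of the energy gap}

Below, $h=\sqrt{1-T/T_c}$ and $\gamma$ is the Euler--Mascheroni constant.

\begin{thm}[BCS energy gap with and without impurities]\label{thm:univ}
In the setting of Theorem~\ref{thm:states} we have the following.
\begin{itemize}
\item[(a)] \emph{(Anderson's theorem.)} If $u\equiv1$ and $\rho=1$, then for every $\nu$,
\[
T_c=T_0,\qquad\Xi=\psi=T_c\,\fBCS(h),\qquad \mathrm d\nn=\frac{|E|\,\mathbf 1_{|E|>\Xi}}{\sqrt{E^2-\Xi^2}}\ud E .
\]
\item[(b)] \emph{(Anisotropy destroys universality.)} If $\nu=0$ and $|u|$ is not constant, then $\Xi<T_c\,\fBCS(h)$ for all $T<T_c=T_0$.
\item[(c)] \emph{(Disorder restores it.)} If $\rho=1$ and $\av u\ne0$, then $T_c>0$ for every $\nu$, and for every $h\in(0,1]$,
\[
\lim_{\nu/T_0\to\infty}\frac{\Xi}{T_c}=\fBCS(h).
\]
\item[(d)] \emph{(Pair breaking.)} If $\av u=0$, then $T_c>0$ if and only if $\nu<\frac\pi2\ee^{-\gamma}T_0$. If $u\equiv1$, then $T_c>0$ if and only if $(1-\rho)\nu<\frac\pi2\ee^{-\gamma}T_0$. If $u\equiv1$ and $0<(1-\rho)\nu<\frac\pi2\ee^{-\gamma}T_0$, then $\psi>0$ but $\Xi=0$ on an interval of temperatures below $T_c$.
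\end{itemize}
\end{thm}

For non-magnetic disorder, (c) and (d) give a dichotomy. As the scattering rate increases, either superconductivity disappears, or $\Xi/T_c$ converges to the universal curve. This holds for every band structure and interaction satisfying our two assumptions.

\begin{rmk}[On the proof]
The free energy is a sum, over frequencies $\omega$, of the quantities $\log|\det(H_\phi-\I\omega)|$. We bound them from above, for all $\phi$ at once, in four steps.
\begin{enumerate}
\item Since there is no nesting, $\phi$ can be replaced by a slowly varying field from a finite set. Large values of $\phi$ are controlled by adding a small local damping.
\item This set has so little entropy that, by Gaussian concentration, the self-consistent Born approximation holds for all of its elements simultaneously.
\item The Born free energy solves a Hamilton--Jacobi equation, with $\sigma^2$ as time. A Hopf--Lax inequality bounds it by a clean determinant with an additional local field.
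\item The inequality $|\det(\xi-\I B)|\le|\det(\xi-\I|B|)|$ leads to a dissipative operator, whose determinant is local to leading order. Optimizing over the additional field gives \eqref{eq:dual}.
\end{enumerate}
\end{rmk}

\begin{rmk}[On the regime]
The disorder tends to zero together with the coupling. We make no claim for fixed $\sigma$ and $\lambda\to0$, where localization may matter. In Theorem~\ref{thm:univ}(c) the limit $\nu/T_0\to\infty$ is taken after $\lambda\to0$. Finally, \eqref{eq:dos} does not exclude an asymptotically negligible density of states inside the gap.
\end{rmk}

\section{Proofs of the main results}\label{sec:proofs}

We write $\eps=T_0$ and, for a small $\delta>0$,
\[
M=\eps^{-\delta},\qquad\omega_-=\eps/M,\qquad\eta=M^{11}\eps,\qquad b=\lceil\eps^{-2/3}\rceil .
\]
Throughout, $T\le\eps$, $\nu\le M\eps$, and $\eps$ is small, depending on $\delta$. Positive constants $c,C$ do not depend on $\delta$ and may change from line to line. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le M^CY$. This absorbs powers of $\log(1/\eps)$. We take $\delta$ so small that each of the finitely many bounds $\prec\eps^c$ below implies a bound by $M^{-20}$.

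\subsection{Reduction to determinants}\label{sec:reduction}

For a function $f$ on $\Lambda$ let $\|f\|_p^p=\Av_y|f_y|^p$ and
\[
\err(f)=\eps+\|f\|_2^2/\eps,\qquad\text{so that}\qquad\|f\|_1\le\|f\|_2\le\err(f).
\]
For a pair field $\phi$ define
\[
\Psi_\omega(\phi)=|\Lambda|^{-1}\log|\det(H_\phi-\I\omega)|,\qquad\cL_\omega(\phi)=\Psi_\omega(\phi)-\Psi_\omega(0).
\]
In \eqref{eq:functional} we write $-\lambda v|\alpha|^2=\min_\Delta\{|\Delta|^2/\lambda v+2\re\bar\Delta\alpha\}$ and minimize over $\Gamma$ first. The minimum of $\Tr H\Gamma-TS[\Gamma]$ is $\frac12\Tr H-T\Tr\log2\cosh(H/2T)$. Moreover,
\begin{equation}\label{eq:matsubara}
T\log\cosh\frac E{2T}=\frac1{2\pi}\int\log\Big(1+\frac{E^2}{\omega^2}\Big)\ud\mm_T,\qquad
\frac{\tanh(E/2T)}{2E}=\frac1\pi\int\frac{\mathrm d\mm_T}{E^2+\omega^2},
\end{equation}
with the obvious limits at $T=0$. Hence
\begin{equation}\label{eq:E}
F_L=\min_\phi\cE(\phi),\qquad\cE(\phi)=\Av_y\sum_r\frac{|\phi_y(r)|^2}{\lambda v(r)}-\frac1\pi\int\cL_\omega(\phi)\ud\mm_T(\omega).
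\end{equation}
The pair field of a minimizing state minimizes $\cE$. It satisfies $\sup_y|\phi_y|\le1$ for small $\lambda$, because $|\alpha(x,y)|\le1$.

For decreasing $F\ge0$ and $\Omega<\Omega'$ we have the elementary bounds
\begin{equation}\label{eq:sums}
\int F\ud\mm_T\le2\int_0^\infty F\ud\omega,\qquad\Big|\int_\Omega^{\Omega'}F\,(\mathrm d\mm_T-\mathrm d\omega)\Big|\le2\pi TF(\Omega).
\end{equation}
We also need the following lemma, proved in Appendix~\ref{app:FS}. Estimates of the type (ii) are familiar from \cite{FST96}. The norm $\|\cdot\|_{\rm Lip}$ includes the supremum norm.

\begin{lem}[Integrals near the Fermi surface]\label{lem:FS}
\begin{itemize}
\item[(i)] Let $0<k\le\frac12$, $e\in\R$, and let $F,E$ be Lipschitz functions on $\mathbb T^d$ with $E\ge k$ and $\|E\|_{\rm Lip}+|e|\le Bk$. Then
\[
\Big|\int\frac{F\ud p}{\xi-e-\I E}-\mathrm{p.v.}\!\int\frac{F\ud p}\xi-\I\pi N\av F\Big|\le CB^2k\log(1/k)\,\|F\|_{\rm Lip}.
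\]
\item[(ii)] Let $R_k=(\xi^2+k^2)^{-1/2}$. Then $\int R_k\le C\log(1+1/k)$ and $\int R_k^2\le C/k$ for all $k>0$. There is $\theta>0$ such that for $k\le\frac12$ and $q\in[-\pi,\pi]^d$,
\[
\int R_k(p)R_k(p+q)\ud p\le C\,\frac{\log(1/k)}k\Big(\frac k{|q|}\Big)^\theta .
\]
\end{itemize}
\end{lem}

In particular, for $\phi\in\CC^\cR$ and $\omega\le\frac12$,
\begin{equation}\label{eq:Pi}
\Pi_\omega(\phi):=\int\frac{|\hat\phi|^2\ud p}{\xi^2+\omega^2}=\frac{\pi N}\omega\av{|\hat\phi|^2}+O\big(|\phi|^2\log(1/\omega)\big).
\end{equation}

Let $A$ be the orthogonal projection onto functions that are constant on each cube $bx+\{0,\dots,b-1\}^d\subset\Lambda$, $x\in\Z^d$, and vanish on the remaining sites. For a pair field $\phi$, let $\phi^{\rm t}_y(r)=\phi_{y-r}(r)$. The following is our main estimate.

\begin{prop}\label{prop:main}
Almost surely, for all sufficiently large $L$, the following holds for all pair fields with $\sup_y|\phi_y|\le1$.
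\begin{itemize}
\item[(a)] For $\omega\in[\omega_-,\eta]$,
\[
\cL_\omega(\phi)\le2\pi N\Av_y\ell_\omega\big(\widehat{(A\phi)_y}\big)+CM^{-3}\err(\phi).
\]
\item[(b)] For $\omega\in[\omega_-,\eta]$ we have $|\partial_\omega\Psi_\omega(0)-2\pi N|\le M^{-3}$. If $\phi$ is constant and $|\phi|\le M\eps$, then also $|\cL_\omega(\phi)-2\pi N\ell_\omega(\hat\phi)|\le M^{-12}\eps$.
\item[(c)] For $\omega\ge\eps$,
\[
\cL_\omega(\phi)-\frac12\Av_y\big[\Pi_\omega(\phi_y)+\Pi_\omega(\phi^{\rm t}_y)\big]\le C\,\frac{\log(1+1/\omega)}{M^4\,\omega}\|\phi\|_2^2+C\frac{\eps^5}{\omega^2}.
\]
If $\phi$ is constant, $|\phi|\le M\eps$ and $\omega\ge\eta$, the same bound holds for the modulus of the left side.
\end{itemize}
\end{prop}

We first deduce Theorems~\ref{thm:energy} and \ref{thm:states}, and prove the proposition in Section~\ref{sec:mainproof}.

\subsection{Proof of Theorem \ref{thm:energy}}

\subsubsection{A priori bounds on the AG functional}

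For $\Omega\ge M^2\eps$ and $\phi\in\CC^\cR$ set
\[
\sQ^\Omega(\phi)=\sQ(\phi)+N\av{|\hat\phi|^2}\int_0^\Omega\frac{\mathrm d\mm_\eps}\omega,\qquad\cE^\Omega(\phi)=\sQ(\phi)+N\cP^\Omega(\hat\phi).
\]
Since $\sQ\ge\lambda\sQ$, \eqref{eq:weak} gives $\sQ(\phi)+C\av{|\hat\phi|^2}\ge c|\phi|^2$. Next, use $\ell_\omega(g)\le\av{|g|}$ for $\omega\le B\eps$ and $\ell_\omega(g)\le\av{|g|^2}/2\omega$ for $\omega>B\eps$. By \eqref{eq:sums}, for $1\le B\le\Omega/\eps$,
\begin{equation}\label{eq:Plower}
\cP^\Omega(g)\ge(\log B-C)\av{|g|^2}-4B\eps\av{|g|}.
\end{equation}
Choosing for $B$ a large constant, we obtain
\begin{equation}\label{eq:coercive}
\sQ^\Omega(\phi)\ge c|\phi|^2,\qquad\cE^\Omega(\phi)\ge c|\phi|^2-C\eps^2 .
\end{equation}
Since $|2q_\omega(g)-\av{|g|^2}/\omega|\le\nu\av{|g|^2}/\omega^2$, Lemma~\ref{lem:ell}(ii) and \eqref{eq:sums} give
\begin{equation}\label{eq:tail}
|\cP^\Omega(g)-\cP(g)|\le C\frac{\nu+\eps}\Omega\|g\|_\infty^2+C\frac{\|g\|_\infty^4}{\Omega^2}.
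\end{equation}
Thus the minimizers of $\cE^\Omega$ and $\cE_{\rm AG}$ are $O(\eps)$, and $\min\cE^\Omega=\min\cE_{\rm AG}+O(\eps^2/M)$. Finally, \eqref{eq:matsubara}, \eqref{eq:sums} and \eqref{eq:Pi} show that for $M^2\eps\le\Omega\le\eta$,
\begin{equation}\label{eq:quadratic}
\sum_r\frac{|\phi(r)|^2}{\lambda v(r)}-\frac1\pi\int_\Omega^\infty\Pi_\omega(\phi)\ud\mm_T=\sQ^\Omega(\phi)+O(|\phi|^2/M).
\end{equation}

\subsubsection{Low frequencies}

The function $\Psi_\omega(\phi)$ is increasing and convex in $\log\omega$. For $\omega\le\omega_-$ this gives
\[
0\le\Psi_{\omega_-}(\phi)-\Psi_\omega(\phi)\le\log_2(\omega_-/\omega)\big[\Psi_{2\omega_-}(\phi)-\Psi_{\omega_-}(\phi)\big].
\]
We apply this to $\phi$ and to $0$. Proposition~\ref{prop:main}(a),(b) then yield $\cL_\omega(\phi)\le C(1+\log(\omega_-/\omega))\err(\phi)$. For constant $\phi=O(\eps)$ they yield the same bound for $|\cL_\omega(\phi)|$. Therefore
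\begin{equation}\label{eq:low}
\int_0^{\omega_-}\cL_\omega(\phi)\ud\mm_T\le\frac CM\big(\eps^2+\|\phi\|_2^2\big),
\end{equation}
and for constant $\phi=O(\eps)$ this bounds the modulus of the integral.

\subsubsection{Upper bound}

Let $\phi$ be constant and equal to a minimizer of $\cE_{\rm AG}$. In \eqref{eq:E} we use \eqref{eq:low} below $\omega_-$, Proposition~\ref{prop:main}(b) on $[\omega_-,\eta]$, and Proposition~\ref{prop:main}(c) with \eqref{eq:quadratic} above $\eta$. The result is
\begin{equation}\label{eq:upper}
F_L\le\cE(\phi)\le\cE^\eta(\phi)+C\eps^2/M\le\min\cE_{\rm AG}+C\eps^2/M .
\end{equation}

\subsubsection{Lower bound}

Let $\Omega=M^2\eps$ and $\sup_y|\phi_y|\le1$. By Proposition~\ref{prop:main}(c) and \eqref{eq:quadratic}, the first term of $\cE(\phi)$ and the frequencies above $\Omega$ together contribute at least
\[
\tfrac12\Av_y\big[\sQ^\Omega(\phi_y)+\sQ^\Omega(\phi^{\rm t}_y)\big]-CM^{-1}(\eps^2+\|\phi\|_2^2).
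\]
If $\mathsf T_r$ is the translation by $r\in\cR$, then $\|A(\mathsf T_r-1)\|=\|(\mathsf T_{-r}-1)A\|\le Cb^{-1/2}$. Hence $\|A\phi^{\rm t}-A\phi\|_2\le C\eps^{1/3}\|\phi\|_2$. Moreover, $A$ is an orthogonal projection and $c|\cdot|^2\le\sQ^\Omega\le C\log(1/\eps)|\cdot|^2$. The last display is therefore at least
\[
\Av_y\sQ^\Omega((A\phi)_y)+c\|\phi-A\phi\|_2^2-CM^{-1}(\eps^2+\|\phi\|_2^2).
\]
Below $\omega_-$ we use \eqref{eq:low} and $\ell_\omega\ge0$. On $[\omega_-,\Omega]$ we use that the defect
\[
\mathsf d_\omega=2\pi N\Av_y\ell_\omega\big(\widehat{(A\phi)_y}\big)-\cL_\omega(\phi)
\]
satisfies $\mathsf d_\omega\ge|\mathsf d_\omega|-CM^{-3}\err(\phi)$, by Proposition~\ref{prop:main}(a). All errors are $O(M^{-1}(\eps^2+\|\phi\|_2^2))$. We write $\|\phi\|_2^2=\|A\phi\|_2^2+\|\phi-A\phi\|_2^2$ and absorb this term using \eqref{eq:coercive}. We arrive at
\begin{equation}\label{eq:lower}
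\begin{split}
\cE(\phi)-\min\cE_{\rm AG}\ge{}&\frac12\Av_y\big[\cE^\Omega((A\phi)_y)-\min\cE^\Omega\big]+c\|\phi-A\phi\|_2^2\\
&+\frac1\pi\int_{\omega_-}^\Omega|\mathsf d_\omega|\ud\mm_T-C\frac{\eps^2}M .
\end{split}
\end{equation}
Together with \eqref{eq:upper}, this proves Theorem~\ref{thm:energy} with $\kappa=\delta/2$.\qed

\subsection{Proof of Theorem \ref{thm:states}}

Consider any sequence $\lambda\to0$, with samples for which Proposition~\ref{prop:main} holds, and with minimizing pair fields $\phi$. It suffices to prove convergence along a subsequence. We measure energies in units of $\eps$, so that $\omega_-\to0$ and $\Omega\to\infty$. By \eqref{eq:upper}, the three non-negative terms on the right side of \eqref{eq:lower} tend to zero.

\subsubsection{The order parameter}

By \eqref{eq:weak} and Assumption~\ref{ass:simple}, $\lambda\sQ$ converges to a non-negative form with kernel $\CC\phi_*$. Hence $\sQ$ has null vectors converging to $\phi_*$, and $\sQ\to\infty$ locally uniformly outside $\CC\phi_*$. By \eqref{eq:tail}, $\cP^\Omega\to\cP$ locally uniformly. Also $\cP(\ee^{\I\vartheta}g)=\cP(g)$. With \eqref{eq:coercive} and Lemma~\ref{lem:Tc} it follows that $\min\cE^\Omega\to N\cP(\psi u)$. It also follows that for every $\varsigma>0$ there is $C_\varsigma$ such that, for small $\lambda$ and all $\varphi\in\CC^\cR$,
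\[
\min_\vartheta|\varphi-\ee^{\I\vartheta}\psi\phi_*|^2\le\varsigma+C_\varsigma\big(\cE^\Omega(\varphi)-\min\cE^\Omega\big).
\]
Now \eqref{eq:lower} gives \eqref{eq:orderpar} and the statement on $F_L$. Since $\ell_\omega$ is Lipschitz and phase invariant, it also gives, along a subsequence,
\begin{equation}\label{eq:Lconv}
(2\pi N)^{-1}\cL_\omega(\phi)\to\ell_\omega(\psi u)\qquad\text{for $\mm_T$-almost every }\omega .
\end{equation}

\subsubsection{The density of states}

The function $P_\phi(\omega)=\frac1\pi\int\frac\omega{E^2+\omega^2}\ud\nn_\phi(E)$ is holomorphic with positive real part on $\{\re\omega>0\}$. For real $\omega$ it equals $\partial_\omega\Psi_\omega(\phi)/2\pi N$. If \eqref{eq:Lconv} holds at $\omega_1<\omega_2$, then by Proposition~\ref{prop:main}(b),
\begin{equation}\label{eq:Pconv}
\int_{\omega_1}^{\omega_2}(P_\phi-1)\ud\omega\to\ell_{\omega_2}(\psi u)-\ell_{\omega_1}(\psi u).
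\end{equation}
In particular $\min_{[\omega_1,\omega_2]}P_\phi$ stays bounded. Thus a subsequence of $P_\phi$ converges locally uniformly to a holomorphic function $P$ with $\re P\ge0$.

We first apply this argument to the constant field $\psi\phi_*$, for which \eqref{eq:Lconv} holds at every $\omega>0$ by Proposition~\ref{prop:main}(b). It shows that $\ell_\omega(\psi u)$ is differentiable in $\omega$, and that $s=1+\partial_\omega\ell_\omega(\psi u)$ extends holomorphically to $\{\re\omega>0\}$ with $\re s\ge0$. Since $0<s\le1$ on $(0,\infty)$, the Herglotz representation theorem yields the measure $\nn$.

For the minimizers, \eqref{eq:Pconv} says that $F(\omega)=\int_{\omega_1}^\omega(P-s)$ vanishes on the support of $\mm_T$, which contains an infinite arithmetic progression. Holomorphic functions with non-negative real part are $O(|\omega|^2)$ on $\{\re\omega\ge1\}$. So $F(\omega)/\omega^3$ is bounded on this half-plane, and its zeros violate the Blaschke condition. Hence $F\equiv0$ and $P=s$. Convergence of Herglotz functions implies vague convergence of their measures, which proves \eqref{eq:dos}.

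Finally, if $\rho=1$ and $g$ is constant, then $(s,z)=(\omega,g)/\sqrt{\omega^2+|g|^2}$ solves \eqref{eq:AGeq}, and
\begin{equation}\label{eq:anderson}
\ell_\omega(g)=\sqrt{\omega^2+|g|^2}-\omega .
\end{equation}
For $\cR=\{0\}$ and $\rho=1$, the objects $\ell_\omega$, $\cE^\Omega$, $\psi$ and $s$ above therefore do not depend on $\nu$. The proof then allows $\nu\le M\eps$ to vary along the sequence.\qed

\subsection{Proof of Proposition \ref{prop:main}}\label{sec:mainproof}

Until Section~\ref{sec:TL} we take $L=L_0$, the smallest multiple of $b$ exceeding $\eps^{-10}$. The momentum sums that occur differ from the corresponding integrals by $O(L_0^{-1}\omega^{-3})$, where $\omega\ge\omega_-$ is the smallest frequency involved. This is negligible, and we replace them by integrals without further comment. Unless stated otherwise, $\omega\in[\omega_-,\eta]$.

Let $\cT=|\Lambda|^{-1}\Tr$. For matrices, $\|X\|_p^p=\cT|X|^p$, and $\|X\|$ is the operator norm. Put $\tau=\diag(1,-1)$ and $\cW=\diag(W_\uparrow,-W_\downarrow)$. For a matrix $Z$ with $\im Z=(Z-Z^*)/2\I>0$ define
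\[
G(Z)=(\tau\xi+\cW-Z)^{-1},\qquad\Psi(Z)=|\Lambda|^{-1}\log|\det(\tau\xi+\cW-Z)| .
\]
Then $\im G>0$, $\|G\|\le\|(\im Z)^{-1}\|$ and $\mathrm d\Psi=-\re\cT(G\ud Z)$.

We enlarge the class of pair fields by a local damping. A \emph{field} is a map $f=(\phi,a_1,a_2):\Lambda\to\CC^{\cR\cup\{0\}}\times[0,\infty)^2$, and
\[
D_f=\begin{pmatrix}\I a_1&-\Delta_\phi\\-\Delta_\phi^*&\I a_2\end{pmatrix},\qquad Z_f=\I\omega+D_f .
\]
We extend $f\mapsto D_f$ linearly to differences of fields. Pair fields are the fields with $a_1=a_2=0$, and for them $\Psi(Z_\phi)=\Psi_\omega(\phi)$. Finally, let
\[
\beta=\mathrm{p.v.}\!\int\frac{\mathrm dp}\xi,\qquad\xi'=\xi-\sigma^2\beta .
\]

\subsubsection{A priori bounds on the resolvent}

Let $R=R_\eta$ and $\|X\|_*=\|R^{-1/2}XR^{-1/2}\|$. By Lemma~\ref{lem:FS}(ii),
\begin{equation}\label{eq:star}
\max_{i,j}|X_{ij}|+\|X\|_1\prec\|X\|_*,\qquad\|XDX'\|_*\le\eta^{-1}\|X\|_*\|D\|\,\|X'\|_* .
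\end{equation}

\begin{lem}\label{lem:apriori}
\begin{itemize}
\item[(i)] We have $\max_j\sum_i|X_{ij}|^4\prec\eps^{c-1}\|X\|_*^4$, and the same bound holds for rows.
\item[(ii)] With $\tilde D_f=R^{1/2}D_fR^{1/2}$,
\[
\|\tilde D_f\|_1\le C\log(1/\eps)\|f\|_1,\qquad\|\tilde D_f\|_2^2\prec\eps^{-1}\|f\|_2^2,\qquad\|\tilde D_{f-Af}\|_2^2\prec\eps^{c-1}\|f\|_2^2 .
\]
\item[(iii)] The convex set $\cG=\{W:\|R^{1/2}\cW R^{1/2}\|\le M^{-4}\}$ has probability at least $1-\ee^{-M}$. If $W\in\cG$, $\|Z\|\prec\eps$ and $\im Z\ge\omega_-/2$, then $\|G(Z)\|_*\prec1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $I(q)=\int R(p)R(p+q)\ud p$ and $Q=\eps^{5/6}$. By Lemma~\ref{lem:FS}(ii), $I(q)\prec\eps^{-1}$ for all $q$, and $I(q)\prec\eps^{c-1}$ for $|q|\ge Q$.

(i) Let $w=R^{1/2}w'$ with $\sum_x|w'(x)|^2=1$. By Plancherel's theorem,
\[
\sum_x|w(x)|^4=\int\Big|\int\overline{\hat w(p)}\,\hat w(p+q)\ud p\Big|^2\mathrm dq,
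\]
where the integrals stand for averages over the dual lattice. The inner integral is at most $\eta^{-1}$. As $d\ge2$, the region $|q|<Q$ contributes at most $CQ^d\eta^{-2}\le C\eps^{-1/3}$. By the Cauchy--Schwarz inequality, the rest is at most $\sup_{|q|\ge Q}I(q)$. Each column of $X$ is of the form $R^{1/2}w'$, with $w'$ of $\ell^2$-norm $\prec\|X\|_*$. This proves (i).

(ii) The matrix $D_f$ is a finite sum of products of a translation, which commutes with $R$, and a multiplication by a component $m$ of $f$ or $\bar f$. We have
\[
\|R^{1/2}mR^{1/2}\|_1\le\|m\|_1\int R,\qquad\|R^{1/2}mR^{1/2}\|_2^2=\sum_q|m_q|^2I(q),
\]
where the Fourier coefficients satisfy $\sum_q|m_q|^2=\|m\|_2^2$. This gives the first two bounds. Let $P_Q$ project onto $|q|<Q$. The Poincar\'e inequality on cubes gives $\|P_Q(1-A)\|=\|(1-A)P_Q\|\le CbQ\le C\eps^{1/6}$, and the third bound follows.

(iii) For Hermitian $n\times n$ matrices $X_x$ and independent standard Gaussians $g_x$, the probability that $\|\sum_xg_xX_x\|\ge t$ is at most $2n\exp(-t^2/2\|\sum_xX_x^2\|)$ \cite[Theorem~4.1]{Tro12}. We apply this for each spin with $X_x=\sigma R^{1/2}|x\rangle\langle x|R^{1/2}$. Then $\|\sum_xX_x^2\|\le\sigma^2\eta^{-1}\int R\le CM^{-10}\log(1/\eps)$, which gives the probability bound.

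Since $R^{1/2}(\tau\xi-\I\eta)R^{1/2}$ is unitary, $G_1=G(\I\eta)$ satisfies $\|G_1\|_*\le2$ on $\cG$. With $Z'=Z-\I\eta$ we have $G=G_1+G_1(Z'+Z'GZ')G_1$. Hence
\begin{equation}\label{eq:Tmatrix}
\|G(Z)\|_*\le2+4\eta^{-1}\big(\|Z'\|+\|Z'G(Z)Z'\|\big),
\end{equation}
which is $\prec1$.
\end{proof}

\subsubsection{Reduction to slowly varying fields}

Let $\Theta=M^{18}\eps$. We call a field \emph{regular} if $|f_x-f_y|\le2\Theta\eps^{1/2}$ for neighboring sites $x,y$, and if it takes values in the convex set
\[
\mathcal C=\big\{f=(\phi,a_1,a_2):\ |f|\le\Theta,\ |f|\le2M^5\min(a_1,a_2)\big\}.
\]

\begin{lem}\label{lem:reg}
There is a deterministic set $\cX$ of regular fields, with $\log|\cX|\le C\eps^{4/3}\log(1/\eps)|\Lambda|$, that has the following property. Let $W\in\cG$, let $f$ be a field, and suppose that $f$ is a pair field or that $W$ is constant. Then there is $f'\in\cX$ with $\err(f')\le C\err(f)$ and
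\[
\|f'-Af\|_1\le CM^{-5}\err(f),\qquad\Psi(Z_f)\le\Psi(Z_{f'})+CM^{-5}\err(f).
\]
\end{lem}

\begin{proof}
Let $f^+$ arise from $f$ by adding $M^{-5}|Af|$ to $a_1$ and $a_2$. Since $\im G>0$, this increases $\Psi$. It suffices to compare $f^+$ with $f'$.

We obtain $f'$ from $Af^+$ in three steps. First, replace all values of modulus larger than $\Theta$ by zero. The result takes values in $\mathcal C$. Second, round each value to a fixed $\eps^2$-net of $\mathcal C$ with at most $\eps^{-C}$ points. Third, average over all translations in a cube of side $b'=\lceil\eps^{-1/2}\rceil$. The field $f'$ is regular, and it is one of at most $\eps^{-C|\Lambda|/b^d}$ fields, which form $\cX$. Moreover $\|f'\|_2\le2\|f\|_2+\eps^2$ and
\begin{equation}\label{eq:L1}
\|f'-Af^+\|_1\le4\|f\|_2^2/\Theta+\eps^2+C\Theta b'/b\le CM^{-18}\err(f).
\end{equation}
This proves the bound on $\|f'-Af\|_1$.

Next we claim that $G'=G(Z_{f'})$ satisfies
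\begin{equation}\label{eq:M12}
\|G'\|_*\le CM^{12}.
\end{equation}
The matrix $P=\im Z_{f'}=\diag(\omega+a_1',\omega+a_2')$ is diagonal, and $\|P^{1/2}G'P^{1/2}\|\le1$. With $Z'=Z_{f'}-\I\eta$, the matrices $Z'P^{-1/2}$ and $P^{-1/2}Z'$ have finite range. As $f'$ is regular, the squared moduli of their entries are at most
\[
C\max_{x,j}\frac{(\eta+|f'_x|)^2}{\omega+a_j'(x)}\le C\Big(\frac{\eta^2}{\omega_-}+M^5\Theta\Big)\le CM^{23}\eps .
\]
So \eqref{eq:M12} follows from \eqref{eq:Tmatrix}.

Now $f^+-f'=(f-Af)+(Af^+-f')$. Let $Y=R^{-1/2}G'R^{-1/2}$, $X_1=-Y\tilde D_{f-Af}$ and $X_2=-Y\tilde D_{Af^+-f'}$. Then
\[
\Psi(Z_{f^+})-\Psi(Z_{f'})=|\Lambda|^{-1}\log|\det(1+X_1+X_2)|\le\re\cT X_1+4\|X_1\|_2^2+2\|X_2\|_1 .
\]
For the inequality, choose an orthonormal basis in which $X_1+X_2$ is triangular, and use $\log|1+x_1+x_2|\le\re x_1+4|x_1|^2+2|x_2|$ for the diagonal entries. (To check the latter, distinguish $|x_1|\le\frac12$ and $|x_1|>\frac12$.)

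By Lemma~\ref{lem:apriori}(ii), \eqref{eq:L1} and \eqref{eq:M12}, we have $\|X_2\|_1\le CM^{-5}\err(f)$ and $\|X_1\|_2^2\prec\eps^c\err(f)$. Finally, $\cT(G(\I\omega)D_{f-Af})=0$. For a pair field this holds because $G(\I\omega)$ is block diagonal. For constant $W$ it holds because $f-Af$ has mean zero. Therefore
\[
|\cT X_1|=\big|\cT\big(G(\I\omega)D_{f'}G'D_{f-Af}\big)\big|\prec\|\tilde D_{f'}\|_2\|\tilde D_{f-Af}\|_2\prec\eps^c\|f\|_2 .\qedhere
\]
\end{proof}

\subsubsection{The self-consistent Born approximation}

The map $\cS[X]=\EE[\cW X\cW]$ preserves positivity. The matrix $\cS[X]$ is diagonal in the site variable, and its $2\times2$ block at $x$ is determined by the block $X_{xx}$ through
\[
\cS\begin{bmatrix}X_{11}&X_{12}\\X_{21}&X_{22}\end{bmatrix}=\sigma^2\begin{pmatrix}X_{11}&-\rho X_{12}\\-\rho X_{21}&X_{22}\end{pmatrix}.
\]
We use the following result of \cite{HRS07}. For a positivity preserving linear map $\cS$, $t\ge0$ and $\im Z>0$, the equation
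\begin{equation}\label{eq:MDE}
\sG=(\tau\xi-Z-t\cS[\sG])^{-1}
\end{equation}
has a unique solution $\sG_t(Z)$ with $\im\sG>0$, and this solution is the limit of the iterates of the right side. The iterates are bounded by $\|(\im Z)^{-1}\|$. Hence $\sG_t(Z)$ is holomorphic in $Z$ and continuous at $t=0$. It is smooth in $t>0$, because $\sqrt t\,\sG_t$ depends only on $(Z-\tau\xi)/\sqrt t$. Define
\[
\Phi_t(Z)=|\Lambda|^{-1}\log|\det(\tau\xi-Z-t\cS[\sG_t])|+\frac t2\re\cT(\sG_t\cS[\sG_t]).
\]
By \eqref{eq:MDE} this expression is stationary in $\sG_t$, so that
\begin{equation}\label{eq:dPhi}
\mathrm d\Phi_t(Z)=-\re\cT(\sG_t\ud Z)-\tfrac12\re\cT(\sG_t\cS[\sG_t])\ud t .
\end{equation}
We write $\sG=\sG_1$ and $\Phi=\Phi_1$.

The solution is stable in the following sense. If $\im Z'\ge\omega_-/4$ and $\|Z-Z'\|\le\omega_-/8$, then
\begin{equation}\label{eq:stable}
\|\sG(Z)-\sG(Z')\|_*\le C\omega_-^{-1}\|Z-Z'\|\,\|\sG(Z')\|_* .
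\end{equation}
Indeed, for any vector $w$, the function $F(\zeta)=(w,\sG(Z'+\zeta(Z-Z'))w)$ is holomorphic with $\im F\ge0$ on the disc of radius $r=\omega_-/(4\|Z-Z'\|)\ge2$. The Borel--Carath\'eodory inequality gives $|F(1)-F(0)|\le4r^{-1}\im F(0)\le4r^{-1}\|\sG(Z')\|_*(w,Rw)$. The norm is at most twice the numerical radius, so \eqref{eq:stable} follows.

We call $Z$ \emph{admissible} if $\im Z\ge\omega_-/2$ and $\|Z\|\le M^{19}\eps$.

\begin{lem}\label{lem:born}
For admissible $Z$ we have $\|\sG(Z)\|_*\prec1$. With probability at least $1-\eps^{10}$, we have $W\in\cG$ and
\begin{align}
\max_{i,j}|G(\I\omega)_{ij}-\sG(\I\omega)_{ij}|&\prec\eps^c,\label{eq:locallaw}\\
\Psi(Z_f)-\Psi(\I\omega)&=\Phi(Z_f)-\Phi(\I\omega)+O_\prec(\eps^{1+c})\label{eq:PsiPhi}
\end{align}
simultaneously for all $\omega\in[\omega_-,\eta]$, all $f\in\cX$, and all constant pair fields $f$ with $|f|\le M\eps$.
\end{lem}

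\begin{proof}
Fix an admissible $Z$ and regard $W$ as a linear function of independent standard Gaussians. By Lemma~\ref{lem:apriori}, on $\cG$ the gradient of $G_{ij}$ has squared norm at most $C\sigma^2\sum_k|G_{ik}|^2|G_{kj}|^2\prec\eps^c$. Since $\cG$ is convex, $G_{ij}$ is Lipschitz on $\cG$. We extend its real and imaginary parts to the whole space, keeping the Lipschitz constant and the bound $2/\omega_-$. This changes the mean by $O(\ee^{-M}/\omega_-)$. Let $\bar G=\EE G$. Gaussian concentration gives
\begin{equation}\label{eq:conc}
\max_{i,j}|G_{ij}-\bar G_{ij}|\prec\eps^c\qquad\text{with probability at least }1-2\ee^{-M}.
\end{equation}
Since always $\|G\|_*\le C/\omega_-$, events of probability $O(\ee^{-M})$ are negligible in the expectations below.

Gaussian integration by parts gives $\EE[\cW G]=-\EE[\cS[G]G]$. With $G^\flat=(\tau\xi-Z-\cS[\bar G])^{-1}$ this reads
\[
\bar G-G^\flat=\EE\big[G^\flat\,\cS[G-\bar G]\,G\big].
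\]
We have $\|\cS[\bar G]\|\prec\eps$ and $\im\cS[\bar G]\ge0$. So Lemma~\ref{lem:apriori}(iii) with $W=0$ gives $\|G^\flat\|_*\prec1$. By \eqref{eq:star} and \eqref{eq:conc}, $\|\bar G-G^\flat\|_*\prec\eps^c$. As in \cite{HT05}, we move the error into the spectral parameter. By uniqueness, $G^\flat=\sG(Z')$ with $Z'=Z+\cS[\bar G-G^\flat]$, and $\|Z-Z'\|\prec\eps^{1+c}$. Now \eqref{eq:stable} yields
\begin{equation}\label{eq:mean}
\|\sG(Z)\|_*\prec1,\qquad\|\EE G(Z)-\sG(Z)\|_*\prec\eps^c .
\end{equation}
Together with \eqref{eq:conc}, this proves \eqref{eq:locallaw} for fixed $\omega$.

Next, integrate \eqref{eq:mean} along the segment from $\I\omega$ to $Z_f$. By \eqref{eq:dPhi} and \eqref{eq:star}, the relation \eqref{eq:PsiPhi} holds for the expectation of its left side. That left side is always $\prec1$. On $\cG$ its gradient has squared norm $\prec\sigma^2|\Lambda|^{-1}\prec\eps|\Lambda|^{-1}$, since the diagonal entries of both resolvents are $\prec1$. Its Lipschitz extension from $\cG$ therefore deviates from its mean by more than $\eps^{13/12}$ with probability at most
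\[
2\exp\big(-M^{-C}\eps^{7/6}|\Lambda|\big).
\]
Since $7/6<4/3$, we can sum this over $f\in\cX$, and over $\eps^4$-nets of the frequencies and of the constant fields. The complement of $\cG$ is counted only once in this sum. We likewise sum the probabilities in \eqref{eq:conc} over the net of frequencies. All quantities are Lipschitz in $Z$ with constant $C\omega_-^{-2}$, so the estimates extend from the nets to all parameters.
\end{proof}

\subsubsection{A local bound for the clean determinant}

Let $\Psi^{\rm cl}(Z)=|\Lambda|^{-1}\log|\det(\tau\xi'-Z)|$. This is $\Psi$ for the constant potential $W_\uparrow=W_\downarrow=-\sigma^2\beta$, which lies in $\cG$. For a value $f=(\phi,a_1,a_2)$ of a field, define the convex Lipschitz function
\[
\cK(f)=\Big\langle\sqrt{\big(\omega+\tfrac{a_1+a_2}2\big)^2+|\hat\phi|^2}\Big\rangle-\omega .
\]

\begin{lem}\label{lem:clean}
For every field $f$,
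\[
\Psi^{\rm cl}(Z_f)-\Psi^{\rm cl}(\I\omega)\le2\pi N\Av_y\cK(f_y)+CM^{-5}\err(f).
\]
\end{lem}

\begin{proof}
By Jensen's inequality, $\Av_y\cK((Af)_y)\le\Av_y\cK(f_y)$. In view of Lemma~\ref{lem:reg}, it therefore suffices to prove the bound for regular $f$, with an error $\prec\eps^{1+c}$.

\emph{Step 1: Passage to a dissipative operator.} The matrix
\[
B=-\I\tau Z_f=\begin{pmatrix}\omega+a_1&\I\Delta_\phi\\-\I\Delta_\phi^*&-\omega-a_2\end{pmatrix}
\]
is Hermitian. We have $\|B\|\prec\eps$, and $|B|\ge\omega$ because $\|Z_f^{-1}\|\le1/\omega$. We claim that
\begin{equation}\label{eq:detineq}
|\det(\tau\xi'-Z_f)|=|\det(\xi'-\I B)|\le|\det(\xi'-\I|B|)| .
\end{equation}
Let $H=|B|^{-1/2}\xi'|B|^{-1/2}$ and $X=H-\I\operatorname{sgn}B$. Then $\frac12(X^*X+XX^*)=H^2+1$. Concavity of $\log\det$ gives $|\det X|^2\le\det(H^2+1)=|\det(H-\I)|^2$, which is \eqref{eq:detineq}. With $V=|B|-\omega\ge0$ and $G_{t,k}=(\xi'-\I k-\I tV)^{-1}$ we conclude that
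\begin{equation}\label{eq:step1}
\Psi^{\rm cl}(Z_f)-\Psi^{\rm cl}(\I\omega)\le\int_0^1\im\cT(VG_{t,\omega})\ud t .
\end{equation}
Let $\omega\le k\le K:=\eps^{3/4}$. Since $\|V\|/k\prec1$, the resolvent identity and Lemma~\ref{lem:FS}(ii) give
\begin{equation}\label{eq:Gtk}
\|G_{t,k}\|\le k^{-1},\qquad\|G_{t,k}\|_2^2\prec k^{-1},\qquad\|G_{t,k}-G_{0,k}\|_1\prec\eps/k,\qquad\|G_{t,k}\|_1\prec1 .
\end{equation}

\emph{Step 2: Increasing the damping.} We show that $G=G_{t,k}$ satisfies
\begin{equation}\label{eq:mourre}
\cT(VG^2)\prec\eps^{1/2},
\end{equation}
by a commutator argument in the spirit of \cite{Mou81}. Let $U_j=\ee^{2\pi\I x_j/L}$ and $\nabla_jX=\frac L{2\pi}(U_j^*XU_j-X)$. On a smooth Fourier multiplier, $\nabla_j$ acts as $\partial/\partial p_j$, up to $O(1/L)$. For matrices $Y,Y'\ge\omega^2$ we have
\begin{equation}\label{eq:sqrt}
\sqrt Y-\sqrt{Y'}=\frac2\pi\int_0^\infty(Y+\zeta^2)^{-1}(Y-Y')(Y'+\zeta^2)^{-1}\zeta^2\ud\zeta .
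\end{equation}
Hence $\|U^*VU-V\|\le\omega^{-1}\|B\|\,\|U^*BU-B\|$ for every unitary $U$. As $B$ has finite range, this gives $\|\nabla_jV\|\prec\eps$. As $f$ is regular, taking translations for $U$ gives $\|[w,V]\|\prec\eps^{3/2}$ for every smooth Fourier multiplier $w$.

We write $1=w_0\xi'+\sum_jw_j\partial_j\xi$, with the uniformly smooth functions
\[
w_0=\frac{\xi'}{\xi'^2+|\nabla\xi|^2},\qquad w_j=\frac{\partial_j\xi}{\xi'^2+|\nabla\xi|^2},
\]
and insert this between the two factors $G$. Since $\|\xi'G\|\prec1$, we have $\cT(VGw_0\xi'G)\prec\eps$. In the other terms we commute $w_j$ to the left of the first factor $G$. As $[G,w_j]=-\I tG[w_j,V]G$, the cost is at most
\[
C\|V\|\,\|[w_j,V]\|\,\|G\|\,\|G\|_2^2\prec\eps^{1/2}.
\]
It remains to bound $\cT(Vw_j\,G\,\partial_j\xi\,G)$. By the resolvent identity,
\[
G\,\partial_j\xi\,G=-\nabla_jG+\I tG(\nabla_jV)G+O(L^{-1}\omega^{-3}).
\]
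By cyclicity of the trace, the first term contributes at most $\|\nabla_j(Vw_j)\|\,\|G\|_1\prec\eps$. The second contributes $\prec\eps^2\|G\|_2^2\prec\eps$. This proves \eqref{eq:mourre}.

Since $\partial_kG=\I G^2$, \eqref{eq:mourre} and \eqref{eq:Gtk} give
\begin{equation}\label{eq:step2}
\cT(VG_{t,\omega})=\cT(VG_{0,K})+O_\prec\big(K\eps^{1/2}+\eps^2/K\big)=\cT(VG_{0,K})+O_\prec(\eps^{5/4}).
\end{equation}

\emph{Step 3: Freezing the field.} Let $B_y$ be the Fourier multiplier obtained from $B$ by replacing $f$ with the constant $f_y$. Let $e_y$ be either of the two basis vectors at $y$. The matrix $B^2-B_y^2$ has finite range, and its entries near $x$ are $\prec\eps^{5/2}(1+|x-y|)$. The symbol of $(B_y^2+\zeta^2)^{-1}$ has $C^1$-norm $\prec(\omega^2+\zeta^2)^{-1}$. By Plancherel's theorem, the $\ell^2$-norm of $(1+|\cdot-y|)(B_y^2+\zeta^2)^{-1}e_y$ obeys the same bound. Thus \eqref{eq:sqrt} gives
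\[
\big\|(|B|-|B_y|)e_y\big\|_{\ell^2}\prec\eps^{3/2}.
\]
Also $\|(\im G_{0,K})e_y\|_{\ell^2}\le CK^{-1/2}=C\eps^{-3/8}$. Therefore
\[
\im\cT(VG_{0,K})=\Av_y\int\frac{K}{\xi'^2+K^2}\big(\Tr_{\CC^2}|B_y(p)|-2\omega\big)\ud p+O_\prec(\eps^{9/8}).
\]
The two eigenvalues of $B_y(p)$ have opposite signs, so that
\[
\Tr_{\CC^2}|B_y(p)|=2\sqrt{\big(\omega+\tfrac{a_1(y)+a_2(y)}2\big)^2+|\hat\phi_y(p)|^2}.
\]
By Lemma~\ref{lem:FS}(i), the last integral equals $2\pi N\cK(f_y)+O_\prec(\eps K)$. Together with \eqref{eq:step1} and \eqref{eq:step2}, this finishes the proof.
\end{proof}

\subsubsection{Emergence of the AG functional}

Let $\Phi^0=\Psi^{\rm cl}(\I\omega)+\sigma^2\beta^2+\pi N\nu$.

\begin{lem}\label{lem:Phi}
\begin{itemize}
\item[(i)] For a constant pair field with $|\phi|\le M\eps$,
\[
\Phi(Z_\phi)=\Phi^0+2\pi N\ell_\omega(\hat\phi)+O_\prec(\eps^2).
\]
Moreover, $\|\sG(\I\omega)-(\tau\xi'-\I\omega-\I\nu)^{-1}\|_*\prec\eps$.
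\item[(ii)] For every field $f=(\phi,a_1,a_2)$,
\[
\Phi(Z_f)\le\Phi^0+2\pi N\Av_y\big[\ell_\omega(\hat\phi_y)+a_1(y)+a_2(y)\big]+CM^{-3}\err(f).
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $(s,z)$ solve \eqref{eq:AGeq} for $g=\hat\phi$. Put $\tilde\omega=\omega+\nu s$, $\tilde g=\hat\phi+\rho\nu z$ and $E=(\tilde\omega^2+|\tilde g|^2)^{1/2}$, now as functions on $\mathbb T^d$. Let
\[
X=\beta\tau+\pi N\begin{pmatrix}\I s&z\\\bar z&\I s\end{pmatrix}.
\]
The operator $G^\sharp=(\tau\xi-Z_\phi-\cS[X])^{-1}$ has the symbol
\[
\frac1{\xi'^2+E^2}\begin{pmatrix}\xi'+\I\tilde\omega&\tilde g\\\bar{\tilde g}&-\xi'+\I\tilde\omega\end{pmatrix}.
\]
By Lemma~\ref{lem:FS}(i) and \eqref{eq:AGeq}, its diagonal block is $G^\sharp_{xx}=X+O_\prec(\eps)$. Hence $G^\sharp=\sG(Z')$, where $Z'=Z_\phi+\cS[X-G^\sharp]=Z_\phi+O_\prec(\eps^2)$. For $\phi=0$ we have $(s,z)=(1,0)$, and the second claim follows from \eqref{eq:stable}. By \eqref{eq:dPhi} and the first statement of Lemma~\ref{lem:born}, $\Phi(Z_\phi)=\Phi(Z')+O_\prec(\eps^2)$. Furthermore,
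\[
\Phi(Z')=\int\log(\xi'^2+E^2)\ud p+\sigma^2\beta^2-\pi N\nu(s^2+\rho|z|^2)+O_\prec(\eps^2).
\]
Interpolating linearly between $\omega$ and $E$ and using Lemma~\ref{lem:FS}(i), we see that the integral equals $\Psi^{\rm cl}(\I\omega)+2\pi N\av{E-\omega}+O_\prec(\eps^2)$. Now \eqref{eq:dual} gives the first claim.

(ii) Equation \eqref{eq:dPhi} is a Hamilton--Jacobi equation for $\Phi_t$. Its characteristics are a standard tool in random matrix theory, going back to \cite{Pas72}. We move along only one half of the characteristic velocity. The other half then produces a term with a sign.

Let $\mathfrak u$ be the real vector space of matrices
\[
Y=\begin{pmatrix}\I s_1&z\\\bar z&\I s_2\end{pmatrix},\qquad s_1,s_2\in\R,\ z\in\CC,\qquad\text{with}\qquad[Y]^2:=\frac{s_1^2+s_2^2}2+\rho|z|^2 .
\]
Then $\CC^{2\times2}=\mathfrak u\oplus\I\mathfrak u$ and $\tau\in\I\mathfrak u$. The symmetric bilinear form $\mathsf b(X,X')=\frac12\Tr_{\CC^2}X\cS[X']$ is real on $\mathfrak u$, and $\mathsf b(Y,Y)=-\sigma^2[Y]^2$. Since $\rho\ge0$, $[\,\cdot\,]$ is a seminorm. We decompose the diagonal blocks of $\sG_t(Z)$ as
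\[
X_x=\beta\tau+\pi N(Y_x+\I Y_x'),\qquad Y_x,Y_x'\in\mathfrak u,\qquad\text{and set}\qquad V_x=\beta\tau+\pi NY_x .
\]
We solve $-\frac{\mathrm d}{\mathrm dt}Z=\cS[V(t,Z)]$ backwards from $Z(1)=Z_f$. As $\im\sG_t>0$, the entries $s_1,s_2$ of $Y_x$ are positive. So $\im Z(t)\ge\omega$, the velocity is bounded, and the solution extends to $t=0$. By \eqref{eq:dPhi},
\begin{align*}
-\frac{\mathrm d}{\mathrm dt}\Phi_t(Z(t))&=\Av_x\re\big[\mathsf b(X_x-V_x,X_x-V_x)-\mathsf b(V_x,V_x)\big]\\
&=\pi N\nu\Av_x\big([Y_x']^2+[Y_x]^2\big)-\sigma^2\beta^2 .
\end{align*}
Let $s_1,s_2\ge0$ and $z$ now denote the entries of $\bar Y_x=\int_0^1Y_x\ud t$. Define the field $w=(\rho z\,\delta_0,s_1,s_2)$, where $\delta_0$ is the basis vector at $r=0$. Then $Z(0)=\sigma^2\beta\tau+Z_{f+\nu w}$. We drop $[Y'_x]^2$, integrate in $t$ and use Jensen's inequality. This gives the Hopf--Lax inequality
\[
\Phi(Z_f)\le\Psi^{\rm cl}(Z_{f+\nu w})+\sigma^2\beta^2-\pi N\nu\Av_x[\bar Y_x]^2 .
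\]
We apply Lemma~\ref{lem:clean}. Since $|w_x|^2\le2[\bar Y_x]^2$ and $\nu\le M\eps$, we obtain
\begin{gather*}
\Phi(Z_f)-\Phi^0\le2\pi N\Av_x\big(\mathsf B_x+CM^{-4}\nu[\bar Y_x]^2\big)+CM^{-5}\err(f),\\
\mathsf B_x:=\cK(f_x+\nu w_x)-\frac\nu2\big(1+[\bar Y_x]^2\big).
\end{gather*}
Formula \eqref{eq:dual} with $s=(s_1+s_2)/2$ shows that $\mathsf B_x\le\ell_\omega(\hat\phi_x)+a_1(x)+a_2(x)$, and this bound is non-negative. Moreover $\cK(f_x+\nu w_x)\le C|f_x|+\nu[\bar Y_x]$, which implies $\nu[\bar Y_x]^2\le2\nu+C|f_x|-4\mathsf B_x$. Hence
\[
\mathsf B_x+CM^{-4}\nu[\bar Y_x]^2\le\ell_\omega(\hat\phi_x)+a_1(x)+a_2(x)+CM^{-4}(\nu+|f_x|),
\]
and (ii) follows.
\end{proof}

\subsubsection{Conclusion in a finite box}

We prove (a)--(c) for $L=L_0$, on the event of Lemma~\ref{lem:born}. By Lemma~\ref{lem:Phi}(i), $\Phi(\I\omega)=\Phi^0+O_\prec(\eps^2)$. Given a pair field $\phi$, choose $f'=(\phi',a_1',a_2')\in\cX$ as in Lemma~\ref{lem:reg}. Then \eqref{eq:PsiPhi} and Lemma~\ref{lem:Phi}(ii) give
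\[
\cL_\omega(\phi)\le2\pi N\Av_y\big[\ell_\omega(\hat\phi'_y)+a_1'(y)+a_2'(y)\big]+CM^{-3}\err(\phi).
\]
Since $\|f'-A\phi\|_1\le CM^{-5}\err(\phi)$, this is (a). The statement on constant fields in (b) follows from \eqref{eq:PsiPhi} and Lemma~\ref{lem:Phi}(i), with an error $\prec\eps^{1+c}$.

Let $G^0=(\tau\xi-\I\omega)^{-1}$. We claim that for all $\omega\ge\omega_-$, and for all indices $i,j$ whose sites are a bounded distance apart,
\begin{equation}\label{eq:normal}
|G(\I\omega)_{ij}-G^0_{ij}|\le CM^{-4}\log(1+1/\omega).
\end{equation}
For $\omega\le\eta$ this follows from \eqref{eq:locallaw}, Lemma~\ref{lem:Phi}(i) and Lemma~\ref{lem:FS}(i). For $\omega\ge\eta$ we have $R_\omega\le R$. If $\|D\|\le CM\eps$, a Neumann series then gives
\begin{equation}\label{eq:neumann}
\big\|R_\omega^{-1/2}\big(G(\I\omega+D)-G^0\big)R_\omega^{-1/2}\big\|\le CM^{-4}.
\end{equation}
With $D=0$ this proves \eqref{eq:normal}. As $\partial_\omega\Psi_\omega(0)=\im\cT G(\I\omega)$, the rest of (b) follows.

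For (c), we apply $\log|\det(1+X)|\le\re\Tr X+\frac12\Tr X^*X$ to the traceless matrix $X=-G(\I\omega)D_\phi$. This gives
\[
\cL_\omega(\phi)\le\frac1{2\omega}\cT\big(D_\phi^2\im G(\I\omega)\big),\qquad D_\phi^2=\diag(\Delta_\phi\Delta_\phi^*,\Delta_\phi^*\Delta_\phi).
\]
With $G^0$ in place of $G(\I\omega)$, the right side equals $\frac12\Av_y[\Pi_\omega(\phi_y)+\Pi_\omega(\phi_y^{\rm t})]$. The difference is controlled by \eqref{eq:normal}, because $D_\phi^2$ has finite range. For the last claim of (c) we use the identity
\begin{equation}\label{eq:second}
\cL_\omega(\phi)=-\int_0^1\re\cT\big(G(\I\omega)D_\phi\,G(\I\omega+tD_\phi)D_\phi\big)\,t\ud t .
\end{equation}
By \eqref{eq:neumann}, replacing both resolvents by $G^0$ costs $CM^{-4}|\phi|^2\int R_\omega^2$, and the result is $\Pi_\omega(\phi)$.

\subsubsection{The thermodynamic limit}\label{sec:TL}

For large $L$ we divide $\Lambda$ into boxes of side $L_0$ and a remainder. We compare $H_\phi$ with the direct sum of the corresponding periodic operators on the boxes and of $\cW$ on the remainder. This changes $\xi$ and $D_\phi$ by matrices of rank at most $C(L_0^{-1}+L_0/L)|\Lambda|$. The product in \eqref{eq:second} has norm at most $C\omega^{-2}$, and it changes by a matrix of comparable rank. Hence $|\cL_\omega(\phi)|\le C\omega^{-2}$ for every sample. For large $L$, $\cL_\omega(\phi)$ differs from the average of its values on the boxes by at most $C\eps^{10}\omega^{-2}$. The same holds for the terms $\Pi_\omega$ in (c) and, with error $C\eps^{10}\omega^{-1}$, for $\partial_\omega\Psi_\omega(0)$.

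The potentials in different boxes are independent. By the strong law of large numbers, almost surely and for large $L$, the event of Lemma~\ref{lem:born} fails in a fraction at most $2\eps^{10}$ of the boxes. Averaging the estimates over the other boxes proves Proposition~\ref{prop:main}.\qed

\subsection{Universal behavior: Proof of Theorem \ref{thm:univ}}

\subsubsection{Parts (a) and (b)}

Let $\cP_0(x)$ be the value of $\cP$ for $\nu=0$ and the constant function $g=x\ge0$. By \eqref{eq:anderson} and \eqref{eq:matsubara}, $\cP_0'(x)=x\,j(x)$ for $x>0$, where
\[
j(x)=\int_\R\bigg\{\frac{\tanh(y/2T_0)}y-\frac{\tanh(\sqrt{y^2+x^2}/2T)}{\sqrt{y^2+x^2}}\bigg\}\ud y .
\]
The function $j$ is strictly increasing. By \eqref{eq:fBCS}, it vanishes at $x_0=T_0\,\fBCS(\sqrt{1-T/T_0})$. In both (a) and (b), \eqref{eq:Tc} gives $T_c=T_0$.

In (a), \eqref{eq:anderson} shows that $\cP(\psi u)=\cP_0(\psi)$. Hence $\psi=x_0$ and $s=\omega/\sqrt{\omega^2+\psi^2}$. Stieltjes inversion gives the formula for $\nn$.

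In (b), we have $\cP(\psi u)=\av{\cP_0(\psi|u|)}$ and $s=\av{\omega/\sqrt{\omega^2+\psi^2u^2}}$. So $\av{u^2j(\psi|u|)}=0$ and $\Xi=\psi\min|u|$. If $|u|$ is not constant, the first identity forces $\psi\min|u|<x_0$.

\subsubsection{Part (c)}

As $T_c\to0$, the right side of \eqref{eq:Tc} is at most $(1-\av u^2)\log(1/T_c)+O(1)$. So there is a solution $T_c\in(0,T_0]$. We choose units with $T_c=1$, fix $T<1$, and let $\nu\to\infty$. Equation \eqref{eq:Tc} allows us to eliminate $T_0$ (see \eqref{eq:slope}):
\[
\cP(xu)=2\lim_{\Omega\to\infty}\Big[x^2\int_0^\Omega q_\omega(u)\ud\mm_1-\int_0^\Omega\ell_\omega(xu)\ud\mm_T\Big].
\]
By Lemma~\ref{lem:ell}(ii) and \eqref{eq:sums}, this limit is uniform in $\nu$. Clearly $2q_\omega(u)\to\av u^2/\omega$. Let $\Var$ denote the variance on $S_F$. For $\rho=1$ the second term of $J$ is $\frac\nu2(\Var n_0+\Var n)$. Constant trial functions and the Cauchy--Schwarz inequality then give, for real $g$,
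\begin{equation}\label{eq:dirty}
0\le\ell_\omega(g)-\Big(\sqrt{\omega^2+\av g^2}-\omega\Big)\le\frac{\Var g}{2\nu}.
\end{equation}
Hence $\cP(xu)\to\cP_0(x\av u)$, where $\cP_0$ is now defined with $1$ in place of $T_0$. By strict convexity in $x^2$ the minimizers converge, that is, $\psi\av u\to\mathsf f:=\fBCS(h)$. By \eqref{eq:dirty} and convexity in $\omega$, $s(\omega)\to\omega/\sqrt{\omega^2+\mathsf f^2}$. So $\nn$ converges vaguely to the measure in (a), and $\limsup\Xi\le\mathsf f$.

It remains to show that $\nn$ has a true gap. Let $y=1/\nu$ and $\tilde E=\sqrt{(s+y\omega)^2+(z+y\psi u)^2}$. For real $z\ne0$ and $y>0$, the equations \eqref{eq:AGeq} are equivalent to
\[
z-\Big\langle\frac{z+y\psi u}{\tilde E}\Big\rangle=0,\qquad\Big\langle\frac{s\psi u-z\omega}{\tilde E}\Big\rangle=0 .
\]
These equations are holomorphic in $(s,z,\omega,y,\psi)$ as long as $\tilde E$ is close to $1$. At $y=0$ and $\psi\av u=\mathsf f$ they have the solution $(s,z)=(\omega,\mathsf f)/\sqrt{\omega^2+\mathsf f^2}$, with $\tilde E=1$, for all complex $|\omega|<\mathsf f$. The Jacobian with respect to $(s,z)$ at this solution is
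\[
\det\begin{pmatrix}zs&z^2\\\mathsf f&-\omega\end{pmatrix}=-\mathsf f\ne0 .
\]
Let $0<\mathsf f'<\mathsf f$. For large $\nu$, the implicit function theorem gives a unique nearby solution that is holomorphic on $|\omega|\le\mathsf f'$. By uniqueness, it is real for real $\omega$, and $s$ is odd. For real $\omega$ close to $\mathsf f'$ we have $s>0$, so it is the solution from Lemma~\ref{lem:ell}(i). Thus $s(\omega)$ continues analytically to the disc and is purely imaginary on the imaginary axis. Stieltjes inversion gives $\nn((-\mathsf f',\mathsf f'))=0$. Hence $\liminf\Xi\ge\mathsf f$.

\subsubsection{Part (d)}

The two thresholds follow from $U(x)=\log(4\ee^\gamma x)+o(1)$ as $x\to\infty$, since the function \eqref{eq:slope} is increasing in $T$.

Let $u\equiv1$ and $\zeta=(1-\rho)\nu>0$. Then \eqref{eq:AGeq} gives $s^2+z^2=1$ and $\psi=z(\omega/s+\zeta)$. If $\psi<\zeta$, it follows that $s(\omega)\ge\sqrt{1-\psi^2/\zeta^2}$ for all $\omega>0$. A gap would imply $s(0+)=0$, so $\Xi=0$. Finally, $\cP(xu)$ is continuous in $T>0$ and strictly convex in $x^2$. Hence $\psi\to0$ as $T\uparrow T_c$, and $0<\psi<\zeta$ on an interval below $T_c$.\qed

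\appendix
\section{Additional proofs}\label{app}

\subsection{The AG functional: Proofs of Lemmas \ref{lem:ell} and \ref{lem:Tc}}\label{app:AG}

\begin{proof}[Proof of Lemma \ref{lem:ell}]
(i) In \eqref{eq:ell} write $\av{n_0}^2=\max_{s\ge0}(2s\av{n_0}-s^2)$ and $|\av n|^2=\max_z(2\re\bar z\av n-|z|^2)$. We may restrict to $s,|z|\le1$. For fixed $(s,z)$ the optimal choice is $n=(g+\rho\nu z)/E$, for which $n_0=(\omega+\nu s)/E$. This proves \eqref{eq:dual}. At a joint maximizer we may take $(s,z)=(\av{n_0},\av n)$, which is \eqref{eq:AGeq}. As a supremum of affine functions of $\omega$, $\ell_\omega(g)$ is convex with subgradient $\av{n_0}-1$.

For uniqueness, let $\|n\|_\infty<1$ and $\tilde\omega=\omega+\nu\av{n_0}$. The gradient of $J$ is $\mathsf Ln$, where $\mathsf Lm=\tilde\omega m/n_0-\rho\nu\av m$. Every solution of \eqref{eq:AGeq} gives a solution $n$ of $\mathsf Ln=g$. With $m_0=\re(\bar nm)/n_0$, the second variation is
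\[
J''(m)=\av{\bar m\,\mathsf Lm}+\tilde\omega\av{m_0^2/n_0}-\nu\av{m_0}^2 .
\]
The Cauchy--Schwarz inequality $|\av m|^2\le\av{n_0}\av{|m|^2/n_0}$, applied to $m$ and to $m_0$, gives
\begin{equation}\label{eq:hessian}
J''(m)\ge\av{\bar m\,\mathsf Lm}+\omega\av{m_0^2/n_0},\qquad\av{\bar m\,\mathsf Lm}\ge\omega\av{|m|^2}.
\end{equation}
So $J$ is strictly convex and the solution is unique. In particular it is real if $g$ is real.

(ii) The first two claims follow from $J\ge0=J(0)$ and $|n|\le1$. Next,
\[
J(n)=\Big[\frac{\omega+\nu}2\av{|n|^2}-\frac{\rho\nu}2|\av n|^2\Big]+\omega\Big\langle1-n_0-\frac{|n|^2}2\Big\rangle+\frac\nu2\Var n_0 .
\]
The last two terms are non-negative. Without them and without the constraint $|n|\le1$, the supremum in \eqref{eq:ell} equals $q_\omega(g)$ and is attained at
\[
n=\frac{g-\av g}{\omega+\nu}+\frac{\av g}{\omega+(1-\rho)\nu}.
\]
If $\|g\|_\infty\le\omega/6$, then $|n|\le3\|g\|_\infty/\omega\le\frac12$ and $\Var n_0\le C\|n\|_\infty^2\|g\|_\infty^2/(\omega+\nu)^2$. So the two omitted terms are $O(\|g\|_\infty^4/\omega^3)$. If $\|g\|_\infty>\omega/6$, then $q_\omega(g)$ itself is of this order.
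\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Tc}]
Let $\ell(\psi)=\ell_\omega(\psi u)$ and work with real functions. The Hessian $J''$ is an invertible multiplication operator plus an operator of finite rank. It is injective by \eqref{eq:hessian}, and hence invertible on $C(S_F)$. So the maximizer $n$ depends smoothly on $\psi$, and
\[
\ell'(\psi)=\av{un}=\psi\av{u\,\mathsf L^{-1}u},\qquad\ell''(\psi)=\av{u\,(J'')^{-1}u}.
\]
By \eqref{eq:hessian}, $\ell''\le\ell'/\psi$. The inequality is strict for $\psi>0$, because the extra term in \eqref{eq:hessian} does not vanish at $m=\mathsf L^{-1}u=n/\psi$. Thus $\ell$ is strictly concave in $\psi^2$, and $\cP(\psi u)$ is strictly convex in $\psi^2$. By \eqref{eq:Plower} it tends to infinity as $\psi\to\infty$, so it has a unique minimizer.

The minimizer is positive if and only if the slope at $\psi^2=0$ is negative. By Lemma~\ref{lem:ell}(ii) and monotone convergence, this slope is
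\begin{multline}\label{eq:slope}
\lim_{\Omega\to\infty}\Big[\int_0^\Omega\frac{\mathrm d\mm_{T_0}}\omega-2\int_0^\Omega q_\omega(u)\ud\mm_T\Big]\\
=\log\frac T{T_0}+(1-\av u^2)\,U\Big(\frac\nu{2\pi T}\Big)+\av u^2\,U\Big(\frac{(1-\rho)\nu}{2\pi T}\Big).
\end{multline}
At $T=0$ it is the limit of the right side, which may be $-\infty$. By convexity, $xU'(x)<\int_0^\infty x(x+y)^{-2}\ud y=1$ for $x>0$. So \eqref{eq:slope} is strictly increasing in $T$. It is non-negative at $T=T_0$, and the claim follows.
\end{proof}

\subsection{Integrals near the Fermi surface: Proof of Lemma \ref{lem:FS}}\label{app:FS}

Near each point of $S_F$ we use analytic coordinates $(x,p')$ with $x=\xi(p)$, together with a smooth partition of unity.

(i) Away from $S_F$, replacing $(\xi-e-\I E)^{-1}$ by $\xi^{-1}$ costs $O(B^2k)$. Near $S_F$, replacing $E(x,p')$ by $E(0,p')$ costs at most $\|F\|_\infty$ times
\[
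C\int_{|x|\le C}\frac{Bk|x|\ud x}{(x-e)^2+k^2}\le CB^2k\log(1/k).
\]
For fixed $p'$, what remains is the Cauchy integral of a compactly supported Lipschitz function at the point $\zeta=e+\I E(0,p')$. By the Plemelj--Privalov theorem, it differs from its boundary value at $0$ by $O(|\zeta|\log(2+1/|\zeta|))$ times the Lipschitz norm. This proves (i).

(ii) The first two bounds are immediate in the coordinates $(x,p')$. For $|q|\le k$ the third follows from the second. For $|q|>k$, consider the functions
\[
g_{t,e}(p)=\frac{\xi(p+te)-\xi(p)}t,\qquad t\ge0,\quad|e|=1,\quad te\in[-\pi,\pi]^d,
\]
with $g_{0,e}=e\cdot\nabla\xi$. They are jointly analytic, and the parameter set is compact. By Assumption~\ref{ass:basic}, for each $(t,e)$ and each point of $S_F$, some directional derivative of $g_{t,e}$ in $p'$, of some order $m\ge0$, is non-zero at that point. This persists for nearby $(t,e,x,p')$. A function on an interval whose $m$-th derivative, $m\ge1$, is bounded away from zero has sublevel sets $\{|g|\le y\}$ of measure $O(y^{1/m})$. By compactness, there are $x_0>0$ and $\theta\in(0,\frac12]$ such that $\{\xi=x,\ |g_{t,e}|\le y\}$ has surface measure at most $Cy^{2\theta}$, for all $|x|\le x_0$, $y\le1$ and $(t,e)$.

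Let $q=te$ and $y=(k/|q|)^{1/2}$. Where $|g_{t,e}|>y$, one of the two factors $R_k$ is at most $2/(y|q|)=2y/k$. This region contributes $O(yk^{-1}\log(1/k))$. The region where $|g_{t,e}|\le y$ and $|\xi|\le x_0$ contributes $O(y^{2\theta}k^{-1}\log(1/k))$. The region $|\xi|>x_0$ contributes $O(\log(1/k))$.\qed

\subsection{The nearest-neighbor dispersion}\label{app:example}

Let $\xi=-2\sum_j\cos p_j-\mu$, with $0\ne\mu\in(-2d,2d)$ non-critical. In the variables $c_j=\cos p_j$, the set $S_F\cap[0,\pi]^d$ is a hyperplane section of the cube $[-1,1]^d$. It is connected, and for each $j$ it meets a face $c_j=\pm1$. The surface $S_F$ is the union of the reflections of this set, so it is connected.

Each function in Assumption~\ref{ass:basic} agrees on $S_F$ with $\xi(\cdot+q)-\xi$ or with $e\cdot\nabla\xi$. These are non-zero functions of the form $\sum_j(a_j\cos p_j+b_j\sin p_j)$. If such a function vanished on an open subset of $S_F$, it would vanish on all of $S_F$ by analyticity. The reflections $p_j\mapsto-p_j$ then give $b_j=0$. The linear form $\sum_ja_jc_j$ would vanish on the hyperplane $\sum_jc_j=-\mu/2\ne0$, so $a_j=0$ as well. This is a contradiction.

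\begin{thebibliography}{DGHL18}
\small
\bibitem[AG59]{AG59} A.~A. Abrikosov and L.~P. Gor'kov. On the theory of superconducting alloys I. \emph{Sov. Phys. JETP} \textbf{8} (1959), 1090.
\bibitem[AG61]{AG61} A.~A. Abrikosov and L.~P. Gor'kov. Contribution to the theory of superconducting alloys with paramagnetic impurities. \emph{Sov. Phys. JETP} \textbf{12} (1961), 1243.
\bibitem[And59]{And59} P.~W. Anderson. Theory of dirty superconductors. \emph{J. Phys. Chem. Solids} \textbf{11} (1959), 26.
\bibitem[BVZ06]{BVZ06} A.~V. Balatsky, I.~Vekhter, and J.-X. Zhu. Impurity-induced states in conventional and unconventional superconductors. \emph{Rev. Mod. Phys.} \textbf{78} (2006), 373.
\bibitem[BCS57]{BCS57} J.~Bardeen, L.~N. Cooper, and J.~R. Schrieffer. Theory of superconductivity. \emph{Phys. Rev.} \textbf{108} (1957), 1175.
\bibitem[BDH25a]{BDH25a} A.~Black, R.~Drogin, and F.~Hern\'andez. Tail bounds for the Dyson series of random Schr\"odinger equations. arXiv:2502.02566.
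\bibitem[BDH25b]{BDH25b} A.~Black, R.~Drogin, and F.~Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. arXiv:2506.06468.
\bibitem[DGHL18]{DGHL18} A.~Deuchert, A.~Geisinger, C.~Hainzl, and M.~Loss. Persistence of translational symmetry in the BCS model with radial pair interaction. \emph{Ann. Henri Poincar\'e} \textbf{19} (2018), 1507.
\bibitem[DHM23]{DHM23} A.~Deuchert, C.~Hainzl, and M.~Maier. Microscopic derivation of Ginzburg--Landau theory and the BCS critical temperature shift in a weak homogeneous magnetic field. \emph{Probab. Math. Phys.} \textbf{4} (2023), 1.
\bibitem[Eil68]{Eil68} G.~Eilenberger. Transformation of Gorkov's equation for type II superconductors into transport-like equations. \emph{Z. Phys.} \textbf{214} (1968), 195.
\bibitem[ESY07]{ESY07} L.~Erd\H{o}s, M.~Salmhofer, and H.-T. Yau. Quantum diffusion for the Anderson model in the scaling limit. \emph{Ann. Henri Poincar\'e} \textbf{8} (2007), 621.
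\bibitem[EY00]{EY00} L.~Erd\H{o}s and H.-T. Yau. Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation. \emph{Comm. Pure Appl. Math.} \textbf{53} (2000), 667.
\bibitem[FST96]{FST96} J.~Feldman, M.~Salmhofer, and E.~Trubowitz. Perturbation theory around nonnested Fermi surfaces I. \emph{J. Stat. Phys.} \textbf{84} (1996), 1209.
\bibitem[FHSS12]{FHSS12} R.~L. Frank, C.~Hainzl, R.~Seiringer, and J.~P. Solovej. Microscopic derivation of Ginzburg--Landau theory. \emph{J. Amer. Math. Soc.} \textbf{25} (2012), 667.
\bibitem[HT05]{HT05} U.~Haagerup and S.~Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. \emph{Ann. of Math.} \textbf{162} (2005), 711.
\bibitem[HHSS08]{HHSS08} C.~Hainzl, E.~Hamza, R.~Seiringer, and J.~P. Solovej. The BCS functional for general pair interactions. \emph{Comm. Math. Phys.} \textbf{281} (2008), 349.
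\bibitem[HS08]{HS08} C.~Hainzl and R.~Seiringer. Critical temperature and energy gap for the BCS equation. \emph{Phys. Rev. B} \textbf{77} (2008), 184517.
\bibitem[HRS07]{HRS07} J.~W. Helton, R.~Rashidi Far, and R.~Speicher. Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints. \emph{Int. Math. Res. Not.} (2007), rnm086.
\bibitem[HL23]{HL23} J.~Henheik and A.~B. Lauritsen. Universal behavior of the BCS energy gap. arXiv:2312.11310.
\bibitem[HLR23]{HLR23} J.~Henheik, A.~B. Lauritsen, and B.~Roos. Universality in low-dimensional BCS theory. \emph{Rev. Math. Phys.} (2023), 2360005.
\bibitem[Hoh64]{Hoh64} P.~Hohenberg. Anisotropic superconductors with nonmagnetic impurities. \emph{Sov. Phys. JETP} \textbf{18} (1964), 834.
\bibitem[Kog09]{Kog09} V.~G. Kogan. Pair-breaking in iron-pnictides. arXiv:0910.4728.
\bibitem[LT23]{LT23} E.~Langmann and C.~Triola. Universal and nonuniversal features of Bardeen--Cooper--Schrieffer theory with finite-range interactions. \emph{Phys. Rev. B} \textbf{108} (2023), 104503.
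\bibitem[MK63]{MK63} D.~Markowitz and L.~P. Kadanoff. Effect of impurities upon critical temperature of anisotropic superconductors. \emph{Phys. Rev.} \textbf{131} (1963), 563.
\bibitem[Mou81]{Mou81} E.~Mourre. Absence of singular continuous spectrum for certain self-adjoint operators. \emph{Comm. Math. Phys.} \textbf{78} (1981), 391.
\bibitem[Ope97]{Ope97} L.~A. Openov. Combined effect of nonmagnetic and magnetic scatterers on the critical temperatures of superconductors with different anisotropies of the gap. \emph{JETP Lett.} \textbf{66} (1997), 661.
\bibitem[Pas72]{Pas72} L.~A. Pastur. On the spectrum of random matrices. \emph{Theoret. and Math. Phys.} \textbf{10} (1972), 67.
\bibitem[Pok61]{Pok61} V.~L. Pokrovskii. Thermodynamics of anisotropic superconductors. \emph{Sov. Phys. JETP} \textbf{13} (1961), 447.
\bibitem[Tro12]{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} \textbf{12} (2012), 389.
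\end{thebibliography}

\end{document}
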